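\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\E}{\mathbb E}
\newcommand{\EE}{\mathbf E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\GG}{\mathbf G}
\newcommand{\BB}{\mathcal B}
\newcommand{\hh}{\mathfrak h}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ww}{\mathsf w}

\newtheorem{definition}{Definition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem*{thrm}{Theorem}

\begin{document}

\title{The entropy of the Weil-Petersson geodesic flow\\ in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Liouville entropy of the Weil-Petersson geodesic flow for closed surfaces of genus $g$ is shown to be asymptotic to $\hh\sqrt g$, for a constant $3/2<\hh\le\sqrt{13/\pi}$. The rescaled principal curvatures of a typical horosphere are shown to have a deterministic limit distribution. Every positive Lyapunov exponent is determined up to powers of $\log g$, and the exponents in the bulk are determined up to constants. The proofs use elliptic estimates independent of the surface to pass random geodesics and Jacobi fields to the hyperbolic plane, where a uniqueness theorem is established for stationary solutions of infinite energy.
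\end{abstract}

\section{Introduction.}

A tangent vector to the moduli space $\mathcal M_g$ at a closed hyperbolic surface $X$ is a harmonic Beltrami differential $\mu$, with Weil-Petersson norm $\|\mu\|^2=\int_X|\mu|^2dA$. The metric is negatively curved, incomplete and of finite volume. Its geodesic flow has infinite topological entropy \cite{BMM}. Burns-Masur-Wilkinson proved that, for the Liouville measure, the unit speed flow is ergodic with finite positive entropy $h_g$ \cite{BMW}. Their argument is for a fixed genus and leaves open the size of the entropy and of the Lyapunov exponents. We determine the growth of the entropy.

\begin{thrm}
The limit $\hh=\lim_{g\to\infty}h_g/\sqrt g$ exists and satisfies
\[
3/2\,<\,\hh\,\le\,\sqrt{13/\pi}\,=\,2.034\ldots.
\]
\end{thrm}

At speed $\sqrt g$ the kinetic energy of a geodesic is asymptotically proportional to the area of the surface, and the flow has entropy $h_g\sqrt g$. The theorem thus says that the entropy per unit area has a positive thermodynamic limit.

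The entropy is the average mean curvature of horospheres, and the limit comes from a law of large numbers for individual horospheres. For almost every unit vector $v$, let $\kappa_1(v)\ge\dots\ge\kappa_{6g-7}(v)$ be the principal curvatures of the horosphere normal to $v$; see Section \ref{riccati}. Let $\chi_1\ge\dots\ge\chi_{6g-7}$ be the positive Lyapunov exponents.

\begin{thrm}
The empirical distribution of the numbers $\sqrt g\,\kappa_i(v)$ converges in Liouville probability to a fixed probability measure on $(0,\infty)$ with mean $\hh/6$. There is a constant $C$ such that, for large $g$ and all $i$,
\[
(\log g)^{-C}\,\le\,\sqrt g\,\chi_i\,\le\,C\sqrt{\log g}.
\]
For $\epsilon g\le i\le(6-\epsilon)g$, the number $\sqrt g\,\chi_i$ lies between positive constants depending only on $\epsilon$.
\end{thrm}

A random surface of large genus is locally the hyperbolic plane, and a random tangent vector is locally a Gaussian field. This does not by itself determine the entropy, since a horosphere depends on the entire future of a geodesic and the geodesic equation is nonlocal on the surface. We first use convexity to replace the future by a finite time interval, with an error independent of the dimension. We then write the geodesic and Jacobi equations on a fixed circle bundle. Uniform bounds for Green's operators give limits that are random solutions on the hyperbolic plane, with law invariant under isometries. The main step is to show that such solutions are determined by their initial data. We do not find a closed form for $\hh$, and we do not show that the distribution of the Lyapunov exponents converges.

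Entropy in negative curvature was bounded above in terms of curvature by Freire-Ma\~n\'e \cite{FM}, and below by Osserman-Sarnak \cite{OS} and Ballmann-Wojtkowski \cite{BaW}. Takhtajan-Teo computed the Ricci curvature $-13/(12\pi)$ of universal Teichm\"uller space \cite{TT}. Bridgeman-Wu found the order of the average scalar curvature of $\mathcal M_g$ \cite{BrW}, and Schumacher-Trapani found its asymptotics \cite{ST}. The bound $\limsup h_g/\sqrt g\le\sqrt{13/\pi}$ follows from their result and the Freire-Ma\~n\'e argument. Wu recently used a related Riccati comparison to bound volumes of balls and to find the order of the diameter of $\mathcal M_g$ \cite{Wu26}. We know of no earlier lower bound for $h_g$ in terms of the genus, and of no earlier convergence result. Large volume limits of entropy and Lyapunov exponents were considered for other systems by Ruelle \cite{Ru} and Sinai-Chernov \cite{SC}. Geodesics of finite energy in universal Teichm\"uller space were studied by Gay-Balmaz-Ratiu \cite{GR}.

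Our elliptic bounds follow Wolpert's method of combining Green's operators with interior estimates to obtain constants independent of the surface \cite{Weq}. The use of an equilibrium measure to control an infinite system goes back to the work surveyed by Lanford \cite{La}. The uniqueness proof adapts Yudovich's argument for the Euler equation \cite{Yu}.

\section{Circle bundles, the geodesic equation and curvature.}

Let $X$ be a closed hyperbolic surface of genus $g$, with area $|X|=4\pi(g-1)$, and put $n=3g-3$. The unit tangent bundle $N$ carries the complex canonical form $\theta$ and the connection form $\varphi$, with
\[
d\theta=-i\varphi\wedge\theta\qquad\mbox{and}\qquad d\varphi=\tfrac i2\,\theta\wedge\bar\theta .
\]
Let $K$, $L=\bar K$, $V$ be the frame dual to $\theta,\bar\theta,\varphi$. These vector fields are divergence free for the volume form $\varphi\wedge d\varphi$. A function has {\em weight} $r$ provided $Vu=iru$. Functions of weight zero are functions on $X$. The operator $K$ raises weight by one, $L$ lowers weight by one, and
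\begin{equation}\label{comm}
[K,L]=-\tfrac i2V.
\end{equation}
On weight $r$ we thus have $KL-LK=r/2$, and the Laplacian is
\[
\Delta=2(KL+LK)=4KL-r.
\]
It is the sum of the squares of the real vector fields $\nabla=(K+L,\,i(K-L))$.

Write $\langle u,v\rangle=\int_Xu\bar v\,dA$. The harmonic Beltrami differentials $\BB(X)$ form the kernel of $K$ in weight $-2$, and the Weil-Petersson metric is $\Re\langle\ ,\ \rangle$. The orthogonal complement of $\BB(X)$ is the range of $L$. Let $P$ be the orthogonal projection onto $\BB(X)$. On weight zero let
\[
D=2(2-\Delta)^{-1}=(1-2KL)^{-1}.
\]
The operator $D$ has a positive symmetric kernel $G(x,y)$, and $D1=1$.

\begin{lemma}\label{lift}
Let $X_t$ be a smooth path in Teichm\"uller space with velocity $\mu_t\in\BB(X_t)$. The unit tangent bundles can be identified so that $V$ and the volume form are independent of $t$ and $\dot K=-\bar\mu L$. The covariant derivative of a vector field $J_t\in\BB(X_t)$ is $J'=P\dot J$, and
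\[
\dot J=J'-2L^2D(J\bar\mu).
\]
\end{lemma}

\begin{proof}
Up to a constant factor, the Weil-Petersson metric is the Riemannian quotient of the $L^2$ metric on the space of hyperbolic metrics, and the horizontal vectors are the real parts of holomorphic quadratic differentials \cite{Tr}. Take a horizontal lift $m_t$ of the path, so that $\dot m=2\Re(\bar\mu\theta^2)$. Transport tangent vectors of the surface by $\dot v=-\frac12m^{-1}\dot m\,v$. The transport is an isometry of tangent planes, and it identifies the circle bundles with $\dot\theta=\mu\bar\theta$. Differentiating the first structure equation gives
\[
-i\dot\varphi\wedge\theta=(K\mu)\,\theta\wedge\bar\theta=0.
\]
Since $\dot\varphi$ is real, it vanishes. The first statement follows by duality.

In dimension two, the Christoffel term of the $L^2$ metric on all Riemannian metrics is pure trace when evaluated on two traceless tensors \cite{FG}. The derivative of $2\Re(\bar J\theta^2)$ differs from $2\Re(\dot{\bar J}\theta^2)$ by a pure trace. Horizontal projection therefore gives $J'=P\dot J$.

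Differentiating $KJ=0$ gives $K\dot J=\bar\mu LJ$. For $F=D(J\bar\mu)$, the rule (\ref{comm}) and $L\bar\mu=0$ give
\[
-2KL^2F=L(1-2KL)F=\bar\mu LJ.
\]
Hence $\dot J+2L^2F$ is harmonic, and so equals $P\dot J$.
\end{proof}

In particular a geodesic satisfies
\begin{equation}\label{geod}
\dot K=-\bar\mu L,\qquad K\mu=0,\qquad \dot\mu=-2L^2f,\qquad (1-2KL)f=|\mu|^2,
\end{equation}
with $f\ge0$. For a unitary basis $\{\mu_j\}$ of $\BB(X)$, the curvature formula of Tromba and Wolpert \cite{Tr,Wch} is
\[
R_{i\bar jk\bar l}=\int_X D(\mu_i\bar\mu_j)\mu_k\bar\mu_l+D(\mu_i\bar\mu_l)\mu_k\bar\mu_j.
\]
The Jacobi equation is $J''=QJ$, where $Q$ is the real symmetric operator with quadratic form $Q[J]=R_{J\bar J\mu\bar\mu}-\Re R_{J\bar\mu J\bar\mu}$. It annihilates $\mu$, and by negative curvature it is positive definite on the real orthogonal complement $\mu^\perp$. Explicitly $QJ=PW$, for
\begin{equation}\label{FW}
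W=fJ+(F-2\bar F)\mu,\qquad (1-2KL)F=J\bar\mu .
\end{equation}
A Jacobi field and its covariant derivative $Y=J'$ accordingly satisfy
\begin{equation}\label{jac}
KJ=KY=0,\qquad \dot J=Y-2L^2F,\qquad \dot Y=W+L\zeta.
\end{equation}
Applying $K$ to the last equation shows that $\zeta=4(1-\Delta)^{-1}(KW-\bar\mu LY)$.

\begin{lemma}\label{pos}
Let $\epsilon\ge0$ be such that $\hat f=f+\epsilon$ is positive, and put $\rho=F/\hat f$. Then
\begin{equation}\label{ground}
Q[J]+\epsilon\|J\|^2\ \ge\ \int_X \hat f\,|J-\rho\mu|^2+\tfrac12\hat f^2|\nabla\rho|^2+4(\Im F)^2.
\end{equation}
Furthermore
\begin{equation}\label{double}
\frac12\iint G(x,y)\,|J(x)\mu(y)-J(y)\mu(x)|^2\ \le\ Q[J]\ \le\ 4\int_Xf|J|^2.
\end{equation}
\end{lemma}

\begin{proof}
With $w=J\bar\mu$ we have
\[
Q[J]=\int f|J|^2+F\bar w-2\Re(Fw)=\int f|J|^2-F\bar w+4\Im F\,\Im w ,
\]
and $\int\Im F\,\Im w\ge\int(\Im F)^2$. Integration by parts gives
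\[
\int F\bar w=\int|F|^2+\tfrac12|\nabla F|^2=\int\hat f|\rho|^2(|\mu|^2+\epsilon)+\tfrac12\hat f^2|\nabla\rho|^2 .
\]
Inequality (\ref{ground}) follows on expanding $|J-\rho\mu|^2$. The left side of (\ref{double}) equals $\int f|J|^2-F\bar w$. The upper bound holds because $|\int F\bar w|$ and $|\int Fw|$ are at most $\int f|J|^2$, by the Cauchy-Schwarz inequality for the measure $G\,dA\,dA$.
\end{proof}

We will use later that the proof of (\ref{ground}) involves only the differential equations and integration by parts.

\section{The Riccati equation and entropy.}\label{riccati}

Let $m$ be the Liouville probability measure on the unit tangent bundle of $\mathcal M_g$. We use the following results of Burns-Masur-Wilkinson \cite[Theorem 1 and Section 3]{BMW}. Almost every geodesic is complete. The flow is ergodic and the Oseledets theorem applies to its derivative. There are $2n-1$ positive exponents $\chi_i$, the negative exponents are the $-\chi_i$, and $h_g=\sum\chi_i<\infty$.

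Consider a complete geodesic, of any speed, and $T>0$. Given $\nu\in\BB(X_0)$, the integral $\int_0^T\|J'\|^2+Q[J]\,dt$ is minimized, subject to $J_0=\nu$, by the unique Jacobi field with $J_0=\nu$ and $J'_T=0$. Define $S_T\nu=-J'_0$. The operator $S_T$ is real symmetric, and the minimum value is $S_T[\nu]$. The function $\|J_t\|^2$ is convex with vanishing derivative at $T$, so it is nonincreasing on $[0,T]$.

\begin{lemma}\label{finite}
The operators $S_T$ increase to a limit $S$, and $S_T\le S\le S_T+1/T$.
\end{lemma}

\begin{proof}
Monotonicity follows from the variational description. For the minimizer $J$ and $\psi=1-t/T$, integration by parts gives
\[
\int_0^T\|(\psi J)'\|^2+Q[\psi J]\,dt=S_T[\nu]+T^{-2}\int_0^T\|J\|^2dt\le S_T[\nu]+\|\nu\|^2/T.
\]
The extension of $\psi J$ by zero is a competitor on every longer interval.
\end{proof}

The Jacobi field with initial data $(\nu,-S\nu)$ is bounded in forward time, and by convexity it is the only such field with initial value $\nu$. Thus $S$ is the second fundamental form of the horosphere, extended by $S\mu=0$. Along the geodesic the forward bounded fields satisfy $J'=-SJ$, and $S'=S^2-Q$. The operator $S$ is homogeneous of degree one in the velocity and positive definite on $\mu^\perp$. For a unit vector, its nonzero eigenvalues are the $\kappa_i$. Traces of $Q$, $S_T$ and $S$ are always real traces.

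The next formulas are known for compact manifolds \cite{FM,BaW}. We check that compactness is not needed.

\begin{lemma}\label{ent}
We have $\sum_{j\le i}\chi_j\le\int\sum_{j\le i}\kappa_j\,dm$ for each $i$, and
\[
h_g=\int\tr S\,dm\ \ge\ \int\tr Q^{1/2}\,dm,\qquad \int\tr S^2\,dm=\int\tr Q\,dm .
\]
\end{lemma}

\begin{proof}
The stable Oseledets space consists of forward bounded Jacobi fields and has dimension $2n-1$, so it is the graph of $-S$ over $\mu^\perp$. For a subspace of these fields, the logarithmic derivative of volume in the $J$ component is minus the trace of the compression of $S$. By Poincar\'e recurrence, $S$ is bounded along a sequence of times tending to infinity. Along that sequence this volume is comparable to the volume in the phase space. The ergodic theorem gives the inequality for partial sums, with equality for the full space.

On $\mu^\perp$ we have
\[
(\tr S)'=\tr S^2-\tr Q\qquad\mbox{and}\qquad(\log\det S)'=\tr S-\tr S^{-1}Q.
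\]
In each equation the two terms on the right are nonnegative. Recurrence and the ergodic theorem show that they have equal integrals. Finally $2\tr Q^{1/2}\le\tr S+\tr S^{-1}Q$.
\end{proof}

\section{Uniform bounds along random geodesics.}\label{bounds}

Write $\ell=\min(1,\sys X)$, where $\sys$ is the systole, and let $\beta=\sum|\mu_j|^2$ be the Bergman density. The symbol $\ww$ denotes a word in $K$ and $L$. The following estimates are $L^p$ versions of estimates in \cite{Weq}.

\begin{lemma}\label{ell}
The following hold for $2\le p<\infty$, with constants independent of the surface.
\begin{enumerate}[\upshape(i)]
\item For $u\in\BB(X)$ we have $\|\ww u\|_p\le C\|u\|_p$ and $\|\ww D(|u|^2)\|_p\le C\|u\|^2_{2p}$, where $C$ depends only on $\ww$.
\item For $c>0$ and $u$ of weight $r$ we have $\|\ww(c-\Delta)^{-1}u\|_p\le C\sum\|\ww'u\|_p$, summed over the words no longer than $\ww$, where $C$ depends on $\ww,c,r,p$.
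\item For $u\in\BB(X)$ we have $\sup|u|^p\le C^p\ell^{-1}\|u\|_p^p$, with $C$ absolute. For an absolute constant $C_0$, we have $\beta\le C_0/\ell$ everywhere, and $\beta\le C_0$ where the injectivity radius is at least one.
\end{enumerate}
\end{lemma}

\begin{proof}
Multiplying $(c-\Delta)v=u$ by $|v|^{p-2}\bar v$ and integrating gives $c\|v\|_p\le\|u\|_p$. Apply the interior $L^p$ estimates \cite{GT} on unit discs of the universal cover, and integrate over the center of the disc. This gives (ii).

For harmonic $u$, the Cauchy estimates bound $|\ww u|$ by a multiple of the average of $|u|$ on a unit disc of the universal cover. Interior estimates then bound $|\ww D(|u|^2)|$ by a multiple of the average of $D(|u|^2)+|u|^2$ on a disc of radius two. Averaging and $D$ are contractions of every $L^p$, which gives (i). By the Margulis lemma a unit disc covers a point of $X$ at most $C/\ell$ times, which gives (iii).
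\end{proof}

The kernel of $P$ is the sum, over the deck group, of the Bergman kernel of the hyperbolic plane $\HH$. At distance $d$ the latter has absolute value
\begin{equation}\label{berg}
\beta_0\cosh^{-4}(d/2),\qquad \beta_0=3/(4\pi)=n/|X|.
\end{equation}
On a disc of fixed radius about a point of injectivity radius at least $R\ge1$, the nonidentity terms of the sum contribute $O(e^{-R})$.

We now choose $X$ according to normalized Weil-Petersson volume, and put $\mu=\sum\xi_j\mu_j$, for independent standard complex Gaussians with $\E|\xi_j|^2=1$. The direction $\mu/\|\mu\|$ has law $m$ and is independent of the speed, and $\|\mu\|/\sqrt n\to1$ in $L^2$. The law of $(X,\mu)$ is invariant under the geodesic flow. We also choose an independent copy $\nu\in\BB(X)$ of $\mu$, and a uniform point of $N$. The expectation of a function on $N$ always refers to its value at that point.

We require the following known results.
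\begin{enumerate}[(a)]
\item $\Prob(\sys\le\epsilon)\le C\epsilon^2$, uniformly in $g$ \cite[Theorem 4.2]{Mi}. Hence $\E\,\ell^{-3/2}\le C$.
\item For each $R$, the injectivity radius at the random point exceeds $R$ with probability tending to one \cite{Mi,Mo}.
\item The function $\sqrt{\sys}$ is Weil-Petersson Lipschitz with an absolute constant \cite{Wu19}.
\item For each $R$, the probability that $\sys\ge R$ has a positive limit \cite{MP}. The Cheeger constant exceeds a positive absolute constant with probability tending to one \cite{Mi}.
\end{enumerate}

Fix $T$. By (b) we can choose $\epsilon_g\to0$ so slowly that $\Prob(\inj<1)e^{q/\epsilon_g}\to0$ for every $q$. Let $\Omega_g$ be the event that $\sys X_t\ge\epsilon_g$ for all $0\le t\le T$.

\begin{lemma}\label{thick}
The probability of $\Omega_g$ tends to one.
\end{lemma}

\begin{proof}
Let $\psi=\max(0,2-\sqrt{\sys/\epsilon_g})$. Outside $\Omega_g$ we have, almost surely, $\psi(X_0)+\int_0^T|d\psi(\mu_t)|\,dt\ge1$. Given $X$, the mean of $|d\psi(\mu)|$ is at most $\|d\psi\|$. By invariance, (a) and (c), the complement of $\Omega_g$ has probability at most $C(1+T\epsilon_g^{-1/2})\epsilon_g^2$.
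\end{proof}

\begin{definition}
Events $E_g\subset\Omega_g$, given for an infinite set of genera, are {\em admissible} provided they depend only on $(X,\mu)$ and $\Prob(E_g)\ge\delta$ for some $\delta>0$. We write $\EE$ for expectation conditioned on $E_g$.
\end{definition}

Invariance, Lemma \ref{ell}(iii) and the choice of $\epsilon_g$ give the following, for all $q$ and all integers $p\ge1$, uniformly for $0\le t\le T$:
\begin{equation}\label{mom}
\begin{gathered}
\limsup_g\EE\,\beta_t^p\le\delta^{-1}C_0^p,\qquad
\limsup_g\EE|\mu_t|^{2p}\le\delta^{-1}p!\,C_0^p,\\
\sup_g\EE\, e^{q|\mu_t|}<\infty .
\end{gathered}
\end{equation}
The last bound uses that the mean of $e^{q|\mu|}$, given $X$ and the point, is at most $2e^{q^2\beta/2}$.

For a real linear map $B$ between tangent spaces, write
\[
|B|_p^p=(2n)^{-1}\tr(B^*B)^{p/2}.
\]
Every real orthonormal basis $\{e_j\}$ of $\BB(X)$ satisfies $\sum|e_j|^2=2\beta$. Applying (\ref{double}) and Jensen's inequality to an eigenbasis of $Q$ gives
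\begin{equation}\label{schatten}
\tr Q^p\le2\cdot4^p\int_Xf^p\beta,\qquad\mbox{and so}\qquad \limsup_g\,\sup_t\,\EE|Q_t|_p^p\le\delta^{-1}(Cp)^p.
\end{equation}

Fix $k\ge1$. For $1\le j\le k$, let $J^j$ be the Jacobi field with $J^j_0=S_T^{j-1}\nu$ and vanishing derivative at $T$. Let $Y^j,F^j,\zeta^j$ be the associated functions in (\ref{FW}) and (\ref{jac}). Then
\begin{equation}\label{bdry}
J^1_0=\nu,\qquad J^{j+1}_0=-Y^j_0,\qquad Y^j_T=0 .
\end{equation}
Write $K=\alpha K_0+\gamma L_0$, in terms of the frame at time zero. Since the volume form is constant and $K$ is divergence free,
\begin{equation}\label{frame}
|\alpha|^2-|\gamma|^2=1,\qquad K_0\alpha+L_0\gamma=0 .
\end{equation}

\begin{lemma}\label{tame}
For admissible events, each derivative in $K_0,L_0,V,\partial_t$ of the functions $\alpha,\gamma,\mu,f,J^j,Y^j,F^j,\zeta^j$ has each moment bounded uniformly in $g$ and $t\in[0,T]$.
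\end{lemma}

\begin{proof}
Call a function $u$ {\em tame} provided $\sup_{g,t}\EE|\ww u|^p<\infty$ for every $p$ and every word in the time $t$ operators. By (\ref{mom}) and Lemma \ref{ell}(i), $\mu$ is tame.

We next consider the Jacobi fields. The map $A_t:\nu\mapsto J^1_t$ is a contraction. Up to parallel transport $A'_t=-\int_t^TQ_sA_s\,ds$, and $S_T=-A'_0$. By H\"older's inequality, each of $J^j_t$ and $Y^j_t$ has the form $B\nu$, where $B$ depends only on $(X,\mu)$ and
\[
|B|_p\le\Big(1+\int_0^T|Q_s|_{kp}\,ds\Big)^k .
\]
Let $b_i$ be the singular values of $B$, with corresponding orthonormal basis $e_i$ of the target. Given $(X,\mu)$, the value of $B\nu$ at a point is a Gaussian with variance $\sigma^2=\frac12\sum b_i^2|e_i|^2$. Jensen's inequality gives $\sigma^{2p}\le\beta_t^{p-1}\sum b_i^{2p}|e_i|^2$, and therefore
\[
\int\sigma^p\le\int\beta_t^{p-1}+2n|B|_{2p}^{2p}.
\]
By (\ref{mom}), (\ref{schatten}) and Lemma \ref{ell}(i), the fields $J^j$ and $Y^j$ are tame.

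Let $\mathcal A$ be the collection of expressions of pure weight formed from $\mu,J^j,Y^j$ by linear combinations, products, conjugation, $K$, $L$ and the operators $(c-\Delta)^{-1}$, $c>0$. It contains $f$, $F^j$ and $\zeta^j$. By H\"older's inequality and Lemma \ref{ell}(ii), its members are tame. It is closed under $\partial_t$, by (\ref{geod}), (\ref{jac}) and the formula
\[
\partial_t(c-\Delta)^{-1}=(c-\Delta)^{-1}\dot\Delta\,(c-\Delta)^{-1}.
\]

It remains to change frames. We have $K_0=\bar\alpha K-\gamma L$, and
\[
\dot\alpha=-\bar\mu\bar\gamma,\qquad\dot\gamma=-\bar\mu\bar\alpha .
\]
Thus $|\alpha|+|\gamma|\le\exp\int_0^T|\mu|\,dt$, and the right side has bounded moments by (\ref{mom}) and Jensen's inequality. We induct on the order $i$ of a derivative in $K_0,L_0$. A derivative of order $i$ of a member of $\mathcal A$ is a polynomial in members of $\mathcal A$ and in derivatives of $\alpha,\gamma,\bar\alpha,\bar\gamma$ of order less than $i$. The derivatives of order $i$ of $\alpha,\gamma$ satisfy a linear system in time, with coefficients bounded by $|\mu|$ and with a forcing term that is a polynomial in quantities already bounded. The inequalities of Gronwall and H\"older complete the induction. Time derivatives are given by the equations, and $V$ acts by constants.
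\end{proof}

\section{Stationary solutions on the hyperbolic plane.}

Let $\GG=PSL(2,\mathbb R)$, the unit tangent bundle of $\HH$, with its left invariant frame $K_0,L_0,V$.

\begin{definition}\label{stat}
A {\em stationary solution} is a random collection of smooth functions $\alpha,\gamma,\mu,f,J^j,Y^j,F^j,\zeta^j$ on $[0,T]\times\GG$, with the same weights as above, such that:
\begin{enumerate}[\upshape(i)]
\item the law is invariant under left translations, and each derivative in $K_0,L_0,V,\partial_t$ has all moments finite, uniformly in $t$;
\item with $K=\alpha K_0+\gamma L_0$, $L=\bar K$ and $\nu=J_0^1$, the equations \textup{(\ref{comm})--(\ref{jac})}, \textup{(\ref{bdry})} and \textup{(\ref{frame})} hold, $f\ge0$, and $K=K_0$ at time zero;
\item the function $M=1+|\mu|^2+|Lf|+|KLf|+|L^2f|$ satisfies $(\E M^p)^{1/p}\le Cp$ for some $C$, all $t$ and all $p\ge2$.
\end{enumerate}
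\end{definition}

\begin{theorem}\label{unique}
For a stationary solution, the law of the initial data $(\mu_0,\nu)$ determines the joint law of $K,\mu,J^1,Y^1,\dots,J^k,Y^k$.
\end{theorem}

\begin{proof}
Take two solutions with the same initial law, and mark the second with a tilde. Couple them to have equal initial data and to be conditionally independent given the data. The joint law is left invariant. In this proof $(u,v)=\E\,u\bar v$, evaluated at any point of $\GG$. The norm $\|\ \|_p$ is the norm of $L^p$ for the probability measure, and $\|\ \|=\|\ \|_2$.

Expectation takes the place of integration over the surface. If $u$ is a function formed from the two solutions, then $\E u$ is constant on $\GG$, and so $\E K_0u=\E L_0u=0$. By (\ref{frame}), $Ku=K_0(\alpha u)+L_0(\gamma u)$. Hence $\E Ku=0$ and
\begin{equation}\label{parts}
(Ku,v)=-(u,Lv).
\end{equation}
Condition (i) justifies each differentiation under the expectation.

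We begin with the geodesic equation. Write $\tilde K=(1+a)K+bL$. Then $|1+a|^2-|b|^2=1$, and so
\begin{equation}\label{inverse}
K-\tilde K=\bar a\tilde K-b\tilde L .
\end{equation}
Put
\[
\omega=(|a|^2+|b|^2+|\tilde\mu-\mu|^2)^{1/2},\qquad\Lambda=M+\tilde M.
\]
From (\ref{geod}),
\[
\dot a=\mu b-\bar{\tilde\mu}\bar b,\qquad
\dot b=\bar\mu-\bar{\tilde\mu}+\bar\mu a-\bar{\tilde\mu}\bar a,\qquad
\partial_t(\tilde\mu-\mu)=-2\sigma,
\]
where $\sigma=\tilde L^2\tilde f-L^2f$. The first two expressions are $O(\Lambda\omega)$ pointwise. To bound $\sigma$, put $u=\tilde f-f$ and $\eta=\tilde L\tilde f-Lf$. Apply (\ref{inverse}) and its conjugate to $\tilde f$ and $\tilde L\tilde f$, and use the equations for $f$ and $\tilde f$. We find pointwise that
\[
Lu=\eta+O(\Lambda\omega),\qquad K\eta=\tfrac12u+O(\Lambda\omega),\qquad L\eta=\sigma+O(\Lambda\omega).
\]
No derivative of $a$ or $b$ appears. The identity $(Lu,\eta)+(u,K\eta)=0$ gives
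\[
\|\eta\|^2+\tfrac12\|u\|^2\le C\|\Lambda\omega\|\,(\|\eta\|+\|u\|).
\]
Thus $\|u\|$, $\|\eta\|$ and $\|K\eta\|$ are at most $C\|\Lambda\omega\|$. Since $\eta$ has weight $-1$, formulas (\ref{comm}) and (\ref{parts}) give $\|L\eta\|^2=\|K\eta\|^2+\frac12\|\eta\|^2$. Therefore $\|\sigma\|\le C\|\Lambda\omega\|$.

Let $y=\|\omega\|^2$. For $p>4$, H\"older's inequality and condition (iii) give
\[
\dot y\le C\|\omega\|\,\|\Lambda\omega\|\le C\|\Lambda\|_p\,\|\omega\|^{2-4/p}\,\|\omega\|_4^{4/p}\le C_1p\,y^{1-2/p},
\]
with $C_1$ independent of $p$ and $t$. Since $y(0)=0$, we have $y(t)\le(2C_1t)^{p/2}$. Letting $p\to\infty$ shows that $y=0$ for $t<1/(2C_1)$. Repeating the argument gives $\tilde K=K$, $\tilde\mu=\mu$ and $\tilde f=f$ on $[0,T]$.

We now treat the Jacobi fields by induction on $j$. Let $J,Y,F,\zeta$ be the differences of the functions with index $j$. They satisfy the linear equations (\ref{FW}) and (\ref{jac}), with $J_0=0$ and $Y_T=0$. By (\ref{parts}) and $KJ=KY=0$,
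\[
\frac{d}{dt}\Re(J,Y)=\|Y\|^2+\Re(W,J).
\]
The proof of (\ref{ground}) applies with expectations in place of integrals, for each $\epsilon>0$. It shows that $\Re(W,J)\ge0$. Since $(J,Y)$ vanishes at both endpoints, $Y=0$. Finally $\frac d{dt}\|J\|^2=2\Re(Y,J)=0$, and so $J=0$.
\end{proof}

We apply uniqueness to limits of closed surfaces. The device of viewing a function from a random frame is that of \cite{ABL}.

\begin{theorem}\label{moments}
For each $T$ and $k$, the normalized trace $(2n)^{-1}\tr S_T^k$ converges in probability to a constant $m_{T,k}\le(CTk)^k$.
\end{theorem}

\begin{proof}
Write $N=\Gamma\backslash\GG$ at time zero, and let $x\in N$ be the random point. Pull back each function $u$ to $\GG$ by $y\mapsto u(xy)$. The resulting law is left invariant, also after conditioning on admissible events. By Lemma \ref{tame} and the Sobolev embedding, the conditioned laws are tight in $C^\infty([0,T]\times\GG)$, and moments converge along weakly convergent subsequences. Every limit is a stationary solution. Indeed the equations are closed conditions, and condition (iii) follows from Lemma \ref{ell}(i) and (\ref{mom}).

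We identify the initial law. Without conditioning, (b) and the remark following (\ref{berg}) show that the finite dimensional distributions of $(\mu_0,\nu)$ converge. The limit is the law $\mathcal G$ of two independent complex Gaussian fields whose covariance is the Bergman kernel of $\HH$. The covariance vanishes at infinity, so $\mathcal G$ is mixing, and in particular ergodic, for $\GG$. A limit of conditioned initial laws is invariant and is bounded by $\delta^{-1}\mathcal G$. By ergodicity it equals $\mathcal G$.

Since $Y_0^k=-S_T^k\nu$ and $\nu$ has real covariance $\frac12I$,
\[
\EE\,(2n)^{-1}\tr S_T^k=-\beta_0^{-1}\,\EE\Re(Y^k_0\bar\nu).
\]
By Theorem \ref{unique} the right side converges, and its limit $m_{T,k}$ is the same for all admissible events. Suppose that along a subsequence the normalized trace exceeds $m_{T,k}+\epsilon$ with probability bounded below. By Lemma \ref{thick}, intersecting this event with $\Omega_g$ gives admissible events, and we have a contradiction. Deviations below $m_{T,k}$ are excluded in the same way. The bound for $m_{T,k}$ follows from $|S_T|_k\le\int_0^T|Q_t|_k\,dt$ and (\ref{schatten}).
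\end{proof}

\section{Applications.}

We now derive the results of the introduction. The operators $Q$ and $S$ continue to refer to the Gaussian velocity $\mu$. We begin with horospheres. The first step is to show that $Q$ has few small eigenvalues.

\begin{lemma}\label{few}
Given $0<\vartheta<\beta_0$, let $\Sigma$ be the sum of the $\lceil\vartheta|X|\rceil$ smallest eigenvalues of $Q$. There is $q>0$ such that $\Prob(\Sigma\ge q|X|)\ge1/2$ for large $g$.
\end{lemma}

\begin{proof}
Let $e_j$ be the corresponding orthonormal eigenvectors. Let $B_x$ be the disc of radius $R$ about a lift of $x\in X$, where $R$ is chosen so that its area is $|B|=8/\vartheta$. Then
\[
8|X|\le\int_X\sum_j\|e_j\|^2_{L^2(B_x)}\,dA(x).
\]
Call $x$ good provided $\inj(x)>R$ and $\int_{B_x}|\mu|^2\ge\tau$. We have $\sum|e_j|^2\le2\beta$ and $\E\beta^2\le\beta_0C_0\E\ell^{-1}\le C$. The expected contribution of the bad points is thus at most $C|B||X|\,\Prob(\mbox{bad})^{1/2}$. By (b) and the convergence to $\mathcal G$, we can fix $\tau>0$ so that, for large $g$, the bad points contribute at most $2|X|$ with probability at least $1/2$.

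At a good point the disc embeds. With distances taken in $L^2(B_x)$, the inequality of Bessel and the identity of Lagrange give
\begin{gather*}
\sum_j\|e_j\|^2_{L^2(B_x)}\le2+\sum_j\dist(e_j,\mathbb C\mu)^2,\\
2\tau\dist(e_j,\mathbb C\mu)^2\le\iint_{B_x\times B_x}|e_j(y)\mu(z)-e_j(z)\mu(y)|^2 .
\end{gather*}
At distances up to $2R$, the kernel $G$ is at least the value $G_R>0$ of the kernel for $\HH$ at distance $2R$. Integrating in $x$ and using (\ref{double}), we find $8|X|\le4|X|+|B|\Sigma/(\tau G_R)$.
\end{proof}

\begin{theorem}\label{horo}
The empirical distribution of the eigenvalues of $S$ converges in probability to a fixed probability measure $\mm$ on $(0,\infty)$. The normalized trace $(2n)^{-1}\tr S$ converges in $L^1$ to the mean $s$ of $\mm$.
\end{theorem}

\begin{proof}
The bound in Theorem \ref{moments} shows that the $m_{T,k}$ are the moments of a unique measure $\mm_T$. Hence the empirical distribution for $S_T$ converges in probability to $\mm_T$ in the Wasserstein $1$-distance. By Lemma \ref{finite}, the ordered eigenvalues of $S$ and $S_T$ differ by at most $1/T$. Thus $\mm_T$ has a limit $\mm$, and the empirical distribution for $S$ converges to $\mm$ in the same sense. By (\ref{schatten}) and Lemma \ref{ell}(iii),
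\begin{equation}\label{ui}
\tr Q\le C\|\mu\|^2/\ell,
\end{equation}
so $n^{-1}\tr Q$ is bounded in $L^{3/2}$. By Lemma \ref{ent}, $\E\tr S^2=\E\tr Q$. The normalized trace of $S$ is therefore bounded in $L^2$, and so converges in $L^1$.

Suppose that $\mm$ has an atom at zero. Then there is $0<\vartheta<\beta_0$ with the following property. For each $0<\epsilon<1/4$, with probability tending to one, $S\le\epsilon$ on a subspace of dimension $\lceil\vartheta|X|\rceil$. A forward bounded Jacobi field starting at a unit vector of the subspace has $\int_0^1\|J'\|^2+Q[J]\,dt\le\epsilon$, and so $\|J_t\|\ge1/2$ on $[0,1]$. The minimax principle gives $\int_0^1\Sigma_t\,dt\le4\epsilon\lceil\vartheta|X|\rceil$. By invariance of the measure, $\limsup\Prob(\Sigma\ge q|X|)\le4\epsilon\vartheta/q$. For small $\epsilon$ this contradicts Lemma \ref{few}.
\end{proof}

For the unit vector $v=\mu/\|\mu\|$, the numbers $\sqrt g\,\kappa_i(v)$ are the nonzero eigenvalues of $S$ multiplied by $\sqrt g/\|\mu\|$. Their limit distribution is thus the dilation of $\mm$ by $1/\sqrt3$.

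\begin{theorem}\label{main}
The ratio $h_g/\sqrt g$ converges to $\hh=2\sqrt3\,s$, and $9/4<\hh^2\le13/\pi$.
\end{theorem}

\begin{proof}
By Lemma \ref{ent} and homogeneity, $h_g\,\E\|\mu\|=\E\tr S$. Convergence follows from Theorem \ref{horo}.

To bound $s$, we compute the first two moments of $Q$. Let $\mathcal R$ be the Hermitian operator on the symmetric square of $\BB(X)$ with form $2\iint G(x,y)|u(x,y)|^2$. Its matrix is $R_{i\bar jk\bar l}$. Let $\mathcal R_1$ be the contraction, with matrix $\sum_kR_{i\bar jk\bar k}$. The complex linear and conjugate linear parts of $Q$ have matrices $\sum R_{i\bar jk\bar l}\xi_k\bar\xi_l$ and $-\sum R_{i\bar jk\bar l}\bar\xi_j\bar\xi_l$. Averaging over $\mu$ by Wick's formula gives
\begin{equation}\label{wick}
\E_\mu\tr Q=2\tr_{\mathbb C}\mathcal R,\qquad \E_\mu\tr Q^2=2\tr_{\mathbb C}\mathcal R_1^2+6\tr_{\mathbb C}\mathcal R^2 .
\end{equation}

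Condition on $\Omega_g$. The expected normalized traces of $Q$ and $Q^2$ are $\beta_0^{-1}\EE\Re(Q\nu\cdot\bar\nu)$ and $\beta_0^{-1}\EE|Q\nu|^2$. By (\ref{FW}), the lift of $Q\nu$ is formed from $\mu$ and $\nu$ by products and by convolution with the integrable kernels of $P$ and $D$ on $\HH$. Truncating the kernels at a large distance makes a uniformly small error in $L^2(\EE)$. Hence the two expectations converge to their values for the Gaussian law $\mathcal G$. Wick's formula evaluates these by (\ref{wick}), with the operators for $\HH$ and with traces per unit area. Let $\beta_0r_1$ and $\beta_0r_2$ be the traces per unit area of $\mathcal R$ and $\mathcal R^2$. The square integrable harmonic Beltrami differentials on $\HH$ form an irreducible representation, so $\mathcal R_1=r_1I$. We conclude that
\[
\EE|Q|_1\to r_1\qquad\mbox{and}\qquad\EE|Q|_2^2\to r_1^2+3r_2 .
\]
By (\ref{ui}) the first limit also holds without conditioning. Lemma \ref{ent} and the inequalities of Cauchy-Schwarz and H\"older now give
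\begin{equation}\label{sbound}
\frac{r_1^3}{r_1^2+3r_2}\ \le\ s^2\ \le\ r_1 .
\end{equation}

We calculate in the unit disc, with $u=1-|z|^2=\cosh^{-2}(d/2)$. For radial functions the area element is $4\pi u^{-2}du$, and $\Delta u^j=j(j-1)u^j-j^2u^{j+1}$. It follows that $D(u^4)=\frac29(u^2+u^3)$. By (\ref{berg}),
\[
r_1=\beta_0\big(1+D(u^4)(0)\big)=\frac{13}{12\pi},
\]
in agreement with \cite{TT,ST}. This gives the upper bound, since $\hh^2=12s^2$.

The symmetric square is the sum of the discrete series representations on differentials of degrees $4+2j$, $j\ge0$, each occurring once \cite{Re}. Their dimensions per unit area, that is their Bergman densities, are $(7+4j)/(4\pi)$. The invariant operator $\mathcal R$ acts on them by scalars $\lambda_j\ge0$. Thus
\[
r_1=\sum_j\frac{7+4j}3\lambda_j,\qquad r_2=\sum_j\frac{7+4j}3\lambda_j^2 .
\]
The first summand contains $e\otimes e$, where $e$ is the unit differential with $|e|^2=\beta_0u^4$. Hence
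\[
\lambda_0=2\beta_0^2\int_\HH u^4D(u^4)\,dA=\frac1\pi\int_0^1(u^4+u^5)\,du=\frac{11}{30\pi}.
\]
The terms of $r_1$ with $j\ge1$ therefore sum to $41/(180\pi)$, and
\[
\pi^2r_2\le\frac73\Big(\frac{11}{30}\Big)^2+\frac3{11}\Big(\frac{41}{180}\Big)^2<0.328 .
\]
Then $\pi^2(r_1^2+3r_2)<2.158$, and (\ref{sbound}) gives $\hh^2>2197/(144\cdot2.158\,\pi)>9/4$.
\end{proof}

We finish with the individual exponents.

\begin{theorem}\label{exponents}
There is a constant $C$ such that, for large $g$,
\[
(\log g)^{-C}\le\sqrt g\,\chi_{6g-7}\le\sqrt g\,\chi_1\le C\sqrt{\log g}.
\]
For each $\epsilon>0$ there is $C_\epsilon$ such that $C_\epsilon^{-1}\le\sqrt g\,\chi_i\le C_\epsilon$ for $\epsilon g\le i\le(6-\epsilon)g$.
\end{theorem}

\begin{proof}
Lemma \ref{ent} gives $i\chi_i\le h_g$ and $(2n-i)\chi_i\ge\int\sum_{j\ge i}\kappa_j\,dm$. The second statement follows from Theorem \ref{main} and the fact that $\mm$ has no atom at zero. For the first statement it is enough to bound the expectations of the largest and smallest eigenvalues of $S$ on $\mu^\perp$.

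Let $p=\lceil\log g\rceil\ge2$. Lemma \ref{ell}(iii), with exponent $2p$, bounds the mean of $\sup|\mu|^2$ given $X$ by $Cp|X|^{1/p}\ell^{-1-1/p}$. By (a) and (\ref{double}),
\begin{equation}\label{sup}
\E\|Q\|\le4\,\E\sup|\mu|^2\le C\log g .
\end{equation}
Lemma \ref{finite} gives $\|S\|\le\int_0^T\|Q_t\|\,dt+1/T$. The upper bound follows on taking $T=(\log g)^{-1/2}$.

For the lower bound, consider surfaces whose Cheeger constant is bounded below and whose systole is large enough that unit discs embed and $\beta\ge1/8$. By (d) they have probability bounded below. On such a surface the isoperimetric inequality gives a radius $R=O(\log\log g)$ for which every metric ball $B$ has area at least $32\log g$. Given $X$, the integral $\int_B|\mu|^2$ is distributed as $\sum t_j|\xi_j|^2$, where $0\le t_j\le1$ and $\sum t_j=\int_B\beta\ge4\log g$. The probability that it is at most one is bounded by $e\prod(1+t_j)^{-1}\le e/g^2$. Apply this to the balls about the $O(g)$ points of a unit net. Since $G(x,y)\ge ce^{-2d(x,y)}$, we find that $\min f\ge(\log g)^{-C}$ with conditional probability tending to one.

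Together with (\ref{sup}) and Cheeger's inequality, this provides an event $E$, of probability at least a constant $\delta>0$, on which the spectral gap of $X$ is bounded below and
\[
\min f\ge(\log g)^{-C},\qquad\sup|\mu|^2\le(\log g)^2,\qquad\|\mu\|^2\ge n/2 .
\]
On $E$, apply (\ref{ground}) with $\epsilon=0$, and let $\rho_0$ be the mean of $\rho$. The Poincar\'e inequality gives $\|J-\rho_0\mu\|^2\le(\log g)^CQ[J]$. Also
\[
(\Im\langle J,\mu\rangle)^2=\Big(\int\Im F\Big)^2\le|X|\,Q[J].
\]
Therefore on $E$ we have $Q\ge q=(\log g)^{-C}$ on $\mu^\perp$, with a larger $C$.

A forward bounded Jacobi field starting at a unit vector $\nu\in\mu^\perp$ remains orthogonal to the velocity. Either $\int_0^1\|J'\|^2dt\ge1/4$, or $\|J\|\ge1/2$ on $[0,1]$. In both cases $S[\nu]$ is at least $q/4$ times the measure of the set of $t\in[0,1]$ with $(X_t,\mu_t)\in E$. By invariance, the smallest eigenvalue of $S$ on $\mu^\perp$ has expectation at least $q\delta/4$.
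\end{proof}

\end{document}
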